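\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\cofib}{cofib}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Row}{\mathrm{Row}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Sec}{\mathrm{Sec}}
\newcommand{\Tow}{\mathrm{Tow}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\abs}{\mathrm{abs}}
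\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}
\begin{center}\LARGE{Determinants over the sphere spectrum and the homology of the automorphism group of Thompson's group}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We refine the determinant $\det(1-A)$ of a square matrix $A$ of finite sets, together with its trace property, to a map of spaces with values in the algebraic $K$-theory of the sphere spectrum. Our main result is that on irreducible matrices this map is a homology isomorphism.

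This identifies the homology of the mapping class group of every infinite irreducible shift of finite type. In particular, the automorphism group of Thompson's group $\V$ has the integral homology of a component of the loop space of Waldhausen's $A(*)$.
\end{abstract}

\section*{Introduction}
\phantomsection\addcontentsline{toc}{section}{Introduction}

In this paper we construct a space-level determinant for matrices of finite sets and use it to compute the homology of a family of discrete groups. We begin with the best known member of the family. Thompson's group $\V$ consists of the homeomorphisms of the Cantor set $\{0,1\}^{\mathbb N}$ that are locally given by replacing one finite prefix by another. Write $K=A(*)$ for the algebraic $K$-theory space of the sphere spectrum $\Sph$, and $\Omega_0K$ for the base point component of its loop space.

\begin{thma}
There are integral homology isomorphisms
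\[
B\Aut(\V)\longrightarrow B\Out(\V)\longrightarrow \Omega_0K .
\]
\end{thma}

Known facts about $K$ now become facts about these groups.
\begin{itemize}
\item The rational homotopy of $K$ is that of $K(\Z)$, so by \cite{Borel}
\[
H^*(\Aut(\V);\Q)\cong\Q[x_4,x_8,x_{12},\dots],\qquad |x_{4i}|=4i .
\]
\item The first two homology groups of $\Aut(\V)$ are $K_2(\Sph)=\Z/2$ and $K_3(\Sph)=\Z/24\oplus\Z/2$, see \cite{BokWal}.
\item By \cite{WJR}, the homology of the stable space of smooth $h$-cobordisms of a disc is a direct summand of the homology of $\Aut(\V)$.
\end{itemize}

Our starting point is the characteristic element of Dotto, Krause, Nikolaus and Patchkoria \cite{DKNP}, a version of $\det(1-tA)$ over an arbitrary ring. It takes the same value on $RS$ and $SR$, and it can be calculated by Gaussian elimination. The following instance of elimination contains the trace property as the case $a=n=0$. If $n$ is strictly triangular, then $1-A$ and $1-A'$ have the same determinant for
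\begin{equation}\label{eq:schur}
A=\begin{pmatrix}a&b\\ c&n\end{pmatrix},\qquad A'=a+b(1+n+n^2+\cdots)c .
\end{equation}
No subtraction occurs here. The formula therefore makes sense for matrices of finite sets, that is for directed graphs, where it replaces a graph by the graph of first returns to a subset of its vertices. We ask for the universal invariant of this operation when equalities are replaced by coherent homotopies.

Let $\G$ be the category of irreducible graphs and the moves \eqref{eq:schur}. We show in \S\ref{sec:aspherical} that the component of its classifying space $|\G|$ containing a graph $E$ is aspherical. Its fundamental group $\M(E)$ is the mapping class group of the shift of finite type defined by $E$. For one vertex with two loops this group is $\Out(\V)$.

A graph with matrix $A$ has an associated finite spectrum $X(E)=\cofib(1-A)$. Call a spectrum \emph{square} if it is the cofibre of an endomorphism of some $\Sph^{\oplus n}$. For square $X$, let $\G_X$ be the space of points of $|\G|$ equipped with an equivalence $X(E)\simeq X$, and let $\Lambda_X\simeq\Omega K$ be the space of paths in $K$ from $0$ to $[X]$. In \S\ref{sec:det} we construct an $\Aut(X)$-equivariant map $\det\colon\G_X\to\Lambda_X$.

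\begin{thmb}
For every square spectrum $X$, the map $\det\colon\G_X\to\Lambda_X$ is an integral homology isomorphism. Consequently, for every irreducible graph $E$, the space $B\M(E)$ has the homology of a component of the fibre of $B\Aut(X(E))\to K$.
\end{thmb}

In degree zero this gives Franks' classification of irreducible shifts of finite type up to flow equivalence \cite{Franks}. If $\det(1-A)\neq0$, then $\M(E)$ has the rational cohomology displayed above. So does the outer automorphism group of every Higman--Thompson group (Corollary \ref{cor:rational}).

The proof has three steps. First, a graph containing a vertex with two loops, joined in both directions to all other vertices, behaves homologically like a matrix over $\Sph$. This lets us realize Volodin's model of $\Omega K$ by graphs, and shows that $\det$ is onto in homology. Second, adjoining a vertex defines operators on the homology of the spaces $\G_X$, and every such operator kills the kernel of $\det$. Third, the kernel of $\det$ is generated, in its lowest non-zero degree, by the images of such kernels under these operators.

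\subsection*{Relation to other work}

Szymik and Wahl \cite{SW} proved that $\V$ itself is acyclic. Li \cite{Li} identified the homology of many topological full groups with that of infinite loop spaces. Proposition \ref{prop:absorbing} is a variant of their results. The automorphisms of the Higman--Thompson groups were described by transducers in \cite{BCMNO}.

Mapping class groups of shifts of finite type were studied by Boyle and Chuysurichay \cite{BC}. They ask whether the kernel of the action on $\pi_0X(E)$ is simple or perfect. For the full $2$-shift it is neither, by Theorem A. We know of no earlier computation of the homology of these groups.

The use of algebraic $K$-theory for symmetries of shifts is due to Wagoner \cite{Wagoner}. Theorem \ref{thm:aspherical} is a version for flows of his theorem that the complex of Markov partitions is contractible, and it uses his idea of refining by longer and longer windows. The realization of matrix operations by moves on graphs was developed in \cite{Franks,Boyle,BoyleWagoner}; see \cite{BS} for a survey. The category $\G$ is analogous to Hatcher's category of simple maps \cite{Hatcher}, and Theorem A to Galatius' theorem on automorphisms of free groups \cite{Galatius}. Our main external inputs are the group completion theorem and the comparison of Volodin's $K$-theory with the plus construction \cite{Suslin,FOV}.

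\tableofcontents

\section{Graphs and their monoids}

In this section we introduce the category $\G$, attach a symmetric monoidal groupoid to every graph, and show that $|\G|$ is the moduli space of these groupoids.

All limits, colimits and fibres are taken in the homotopy invariant sense. A \emph{monoid} is an $E_\infty$-monoid in spaces, written additively. The groupoid $\Fin$ of finite sets is the free monoid on one generator. Imposing a relation $a\sim b$ means taking the coequalizer of the two maps out of $\Fin$. A map is \emph{acyclic} if its fibres have the integral homology of a point. Such maps are closed under composition, base change and colimits.

\subsection{Preliminaries: The category of graphs}

\begin{defn}
Let $S$ be a finite set. A \emph{graph} $E$ with \emph{sinks} $S$ consists of a finite set $V$ of \emph{ordinary vertices} and finite sets $A_{vw}$ of edges from $v\in V$ to $w\in V\sqcup S$. A subset $W\subseteq V$ is \emph{removable} if it contains no closed path of positive length. In that case $E/W$ is the graph with ordinary vertices $V\setminus W$ whose edges are the paths of positive length with endpoints outside $W$ and interior vertices in $W$.

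Graphs with sinks $S$ form a category $\Gr(S)$. A morphism $E\to E'$, called an \emph{elimination}, is a removable set $W$ with an isomorphism $E/W\cong E'$ fixing $S$. We also write $E'\subseteq E$.
\end{defn}

\begin{example}\label{ex:trace}
Take a bipartite graph whose edges in the two directions are given by matrices $R$ and $R'$. Eliminating one class of vertices gives $RR'$, and eliminating the other gives $R'R$.
\end{example}

A graph without sinks is \emph{irreducible} if exactly one of its strongly connected components contains a closed path, and this \emph{main component} is not a single cycle. These graphs form a union of components $\G$ of $\Gr(\emptyset)$. Eliminating everything outside the main component is functorial. By simplicial approximation, every map from a finite complex to $|\G|$ is therefore represented by a \emph{family}. By this we mean a finite poset $P$ with a functor $p\mapsto E_p$ to strongly connected graphs in $\G^{\mathrm{op}}$, so that $E_p\subseteq E_q$ for $p\leq q$.

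We deform families by the following principle. The Grothendieck construction of a functor from $P$ to contractible posets has the same classifying space as $P$. A functor defined on it thus determines a homotopy class of maps out of $|P|$. This class can be computed on any section, or on any subfunctor with contractible values.

\subsection{The monoid of a graph}

Let $E[r]$ be obtained by replacing every ordinary vertex $v$ by a path $v_0\to\dots\to v_r$, with the old edges arriving at $v_0$ and leaving from $v_r$. An injection $[r']\to[r]$ of ordinals gives $E[r']\subseteq E[r]$, naturally in $E$. For a functor $F$ from $\Gr(S)$ to spaces we put
\[
\Ch F(E)=\colim_{[r]\in\Delta_{\mathrm{inj}}^{\mathrm{op}}}F(E[r]),
\]
and write $\iota_F\colon F\to\Ch F$ for the inclusion of $r=0$.

\begin{lemma}\label{lem:chain}
Suppose that $\Ch F$ sends all morphisms to equivalences. Then $\colim\iota_F$ is an equivalence. In particular, the fibre of $\colim F\to|\Gr(S)|$ over $E$ is $\Ch F(E)$.
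\end{lemma}

\begin{proof}
The functor $([r],E)\mapsto E[r]$ induces a left inverse $\mu_F$ of $\colim\iota_F$, natural in $F$. By hypothesis $\iota_{\Ch F}$ is an equivalence, and hence so is $\mu_{\Ch F}$. The lexicographic product of ordinals gives a map $\Ch\,\Ch F\to\Ch F$ which is left inverse to both $\iota_{\Ch F}$ and $\Ch(\iota_F)$. Thus $\Ch(\iota_F)$ is an equivalence. Therefore
\[
(\colim\iota_F)\circ\mu_F\simeq\mu_{\Ch F}\circ\colim\Ch(\iota_F)
\]
is an equivalence, and $\colim\iota_F$ also has a right inverse.
\end{proof}

Let $\Row(E)=\Fin^{V\sqcup S}$ be the free monoid on generators $g_v$. Its objects are called \emph{rows}, and an ordinary vertex $v$ has the row $A_v=\sum_wA_{vw}g_w$. This is a functor of $E$: eliminating $W$ sends $g_w$, for $w\in W$, to the sum of the endpoints of the paths that start at $w$ and stop on first leaving $W$.

\begin{defn}
The \emph{monoid of $E$} is $\B(E)=\Ch\,\Row(E)$.
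\end{defn}

We have $\Row(E[r])=\Row(E)\oplus(\Fin^V)^{\oplus r}$. The face maps are those of the standard simplicial model for the coequalizer of the two maps $\Fin^V\to\Row(E)$ given by $g_v\mapsto g_v$ and $g_v\mapsto A_v$. Realizations of monoids are computed in spaces, so
\[
\B(E)=\Fin^{V\sqcup S}/(g_v\sim A_v,\ v\in V).
\]
Eliminating one vertex cancels its generator against its relation. Hence $\B$ sends all morphisms to equivalences. Its group completion is the spectrum
\[
X(E)=\cofib\big(1-A\colon\Sph^V\to\Sph^{V\sqcup S}\big).
\]

\begin{cor}\label{cor:fibres}
Let $J$ be a finite set. The classifying space of the category of graphs equipped with $J$ additional rows has fibre $\B(E)^J$ over $E\in|\Gr(S)|$. The map $|\Gr(J)|\to|\Gr(\emptyset)|$ deleting the sinks has fibre $\B(E^t)^J$, where $E^t$ is the reversed graph.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:chain} to $\Row(E)^J$ and to $\Row(E^t)^J$. The edges into a sink form an object of $\Row(E^t)$, which we call a \emph{column}.
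\end{proof}

Let $C_v$ be the compact space of paths from $v$ that are infinite or end at a sink. A \emph{prefix replacement} is a map $\mu\xi\mapsto\mu'\xi$, where $\mu$ and $\mu'$ are finite paths with the same endpoint. The proof of the next lemma is Stein's argument \cite{Stein}.

\begin{lemma}\label{lem:concrete}
Suppose that every ordinary vertex has an outgoing edge, and that every closed path contains a vertex with at least two outgoing edges. Then $\B(E)$ is the groupoid of finite disjoint unions of the spaces $C_v$, with the homeomorphisms that are locally prefix replacements.
\end{lemma}

\begin{proof}
Decomposing $C_v$ according to the first edge gives a map from $\B(E)$ to this groupoid. Fix an object $U$. A \emph{decomposition} is an isomorphism $\coprod C_{v_i}\to U$, up to permuting the pieces. Decompositions form a directed poset under repeated expansion of pieces along their first edge. The fibre over $U$ is the subcomplex of its nerve formed by the chains $d<\dots<d'$ which are \emph{elementary}, meaning that $d'$ is obtained by expanding some pieces of $d$ once.

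If $d<d'$ is not elementary, then the open interval between them is contractible. Indeed, let $z_0$ be the largest elementary expansion of $d$ below $z$; then $z\geq z_0\leq d'_0$ is a contraction. Adding the non-elementary intervals in order of size thus does not change the homotopy type. The result is the whole nerve, which is contractible.
\end{proof}

\begin{defn}
For an irreducible graph $E$, let $\M(E)$ be the group of isomorphism classes of symmetric monoidal self-equivalences of $\B(E)$.
\end{defn}

Let $E$ and $E'$ be strongly connected and irreducible. Decompositions of an object $U$ of $\B(E)$ into two or three summands recover the Boolean algebra of its clopen subsets. By Stone duality, an equivalence $\Phi\colon\B(E)\to\B(E')$ is therefore given by homeomorphisms $U\to\Phi U$ that are natural for inclusions of summands. A monoidal automorphism of $\Phi$ fixes every summand and is thus trivial. So the space of automorphisms of the monoid $\B(E)$ is the discrete group $\M(E)$.

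\begin{example}\label{ex:thompson}
Let $E$ have one vertex and $n\geq2$ loops, and let $U=r\cdot g$ with $r\geq1$. Then $\Aut(U)$ is the Higman--Thompson group $\V_{n,r}$. By Rubin's theorem, each automorphism of $\V_{n,r}$ is conjugation by a unique homeomorphism of $U$, see \cite{Rubin,BCMNO}. Every germ of a prefix replacement is the germ of an element of $\V_{n,r}$. Hence these homeomorphisms are exactly those preserving the class of local prefix replacements, and each defines a self-equivalence of $\B(E)$. It follows that $\Out(\V_{n,r})$ is the stabilizer in $\M(E)$ of the class $r\in\pi_0X(E)=\Z/(n-1)$. For $n=2$ we get $\M(E)=\Out(\V)$.
\end{example}

\subsection{Cross sections}

Let $E$ be strongly connected and irreducible. A \emph{word} is a finite path, possibly of length zero. An occurrence of a word in a path occupies an interval of positions. We say that $[a',b']$ is \emph{buried} in $[a,b]$ if $a<a'$ and $b'<b$.

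\begin{defn}
A finite set of words is \emph{unnested} if none of its members has an occurrence buried in another. It is a \emph{cross section} if moreover every bi-infinite path contains one of its members.
\end{defn}

The occurrences of a cross section $\cW$ in a bi-infinite path are totally ordered, with both endpoints weakly increasing. Let $D(\cW)$ be the following graph with vertex set $\cW$. An edge from $w$ to $w'$ is a word beginning with an occurrence of $w$ and ending with a later occurrence of $w'$, with no occurrence in between.

Any occurrence between two given ones lies in the word that they span. Hence overlapping the edges identifies the bi-infinite paths of $D(\cW)$ with those of $E$. An inclusion $\cW\subseteq\cW'$ gives $D(\cW)\subseteq D(\cW')$, and the words of length zero give back $E$. If $E'\subseteq E$, then a cross section of $E'$ is also one of $E$, with the same graph.

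\begin{lemma}\label{lem:sections}
For an unnested set $\cT$, the poset $\Sec_\cT(E)$ of cross sections containing $\cT$ is contractible. So is the poset of cross sections all of whose words have length at least $n$.
\end{lemma}

\begin{proof}
Take a finite subposet and a number $k$ exceeding the lengths of all words involved. For $\ell=0,\dots,k-1$ in turn, consider the words $w$ of length $\ell$ that do not end with a word of $\cT$. First add all their one-step extensions $we$, and then remove them.

We check that the intermediate set is unnested. If $we$ is buried in a word, then so is $w$. If a word is buried in $we$ but not in $w$, then it is a proper suffix of $w$. By the earlier steps it ends with a word of $\cT$, and then so does $w$, a contradiction. Each step is thus a zigzag of natural inclusions.

Now do the same on the left. At the end every word either has length $k$, or is shorter and both begins and ends with a word of $\cT$. Let $\cW_k$ be the set of all such words $w$ for which $\cT\cup\{w\}$ is unnested. It is unnested, because a buried word has length less than $k$ and so contains a word of $\cT$. It is a cross section, because a path avoiding $\cT$ has all its subwords of length $k$ in $\cW_k$. Our subposet has been moved below the single element $\cW_k$. For $\cT=\emptyset$ the same homotopy proves the second claim.
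\end{proof}

\subsection{The classifying space of irreducible graphs}\label{sec:aspherical}

\begin{theorem}\label{thm:aspherical}
The functor $\B$ identifies $|\G|$ with a union of components of the moduli space of monoids. In particular, the component of $E$ is $B\M(E)$.
\end{theorem}

All graphs in this subsection are strongly connected and irreducible. Fix $E_0$, and let $\widetilde\G$ be the covering of $\G$ formed by the graphs $E$ with an isomorphism class of equivalences $\Phi\colon\B(E)\to\B(E_0)$. We have to show that $\widetilde\G$ is contractible.

A \emph{chart} at a vertex $v$ is an embedding $C_v\to C_u$, with $u$ a vertex of $E_0$, obtained by identifying $\Phi(g_v)$ with a summand of $g_u$. A \emph{labelling} of $(E,\Phi)$ is a functor $\lambda$ between the path categories of $E$ and $E_0$, with charts $\phi_v\colon C_v\to C_{\lambda v}$ such that
\[
\phi_v(e\xi)=\lambda(e)\phi_w(\xi)
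\]
for every edge $e\colon v\to w$. A closed path at $v$ maps $C_v$ onto a proper subset, so its label has positive length. Hence $\phi_v$ is just $\lambda$ applied to infinite paths, and $\lambda$ determines $\Phi$. A labelling is \emph{reduced} if, for every $v$, the paths in $\phi_v(C_v)$ have no common first edge.

\begin{lemma}\label{lem:labels}
\leavevmode
\begin{enumerate}
\item A pair $(E,\Phi)$ has at most one reduced labelling.
\item There is an $n$ such that $D(\cW)$, with the induced equivalence, has a reduced labelling whenever all words of $\cW$ have length at least $n$.
\item For any labelling, every bi-infinite path of $E_0$ has exactly one lift to a bi-infinite path of $E$. The lift near a given position depends only on a bounded part of the path.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), two reduced labellings $\lambda,\lambda'$ differ by local prefix replacements $\theta_v$. These satisfy $\theta_u(\lambda(p)\xi)=\lambda'(p)\theta_v(\xi)$ for every path $p$ from $u$ to $v$. For long $p$ the left side is $\mu\xi$ with $\mu$ independent of $\xi$. Comparing longest common prefixes gives $\mu=\lambda'(p)$ and $\theta_v=\mathrm{id}$.

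For (2), the equivalence $\B(D(\cW))\simeq\B(E)$ sends the generator of a word to the generator of its endpoint. Choose any charts $\phi_v$ for $E$; this is possible because every object of $\B(E_0)$ is a summand of every generator. Choose $n$ such that for each edge $e\colon v\to v'$ the map $\phi_v\circ e\circ\phi_{v'}^{-1}$ is a single prefix replacement on the image of each cylinder of length $n$. If the last $n$ edges of a word $w$ form a path $w^*$ starting at $u$, give $w$ the chart $\xi\mapsto\phi_u(w^*\xi)$. In these charts, appending an edge to a word acts by a single prefix replacement, and hence so does every edge of $D(\cW)$. Now remove from each chart the longest common prefix of its image. Then every edge acts by prepending a word, as required.

For (3), the open set $\lambda(C_v)$ contains paths passing through any given word of $E_0$. So lifts exist by compactness. For vertices $v,v'$ and a word $\nu$ no longer than the longest edge label, the relation $\lambda(\xi)=\nu\lambda(\xi')$ defines an isomorphism between summands of $\Phi(g_v)$ and $\Phi(g_{v'})$. Since $\Phi$ is full, it is given by finitely many prefix replacements $\mu\zeta\mapsto\mu'\zeta$ in $E$, and these satisfy $\lambda(\mu)=\nu\lambda(\mu')$. Hence two lifts merge within a bounded distance after any position, and so they are equal. The last assertion follows by compactness.
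\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aspherical}]
Take a family in $\widetilde\G$. By Lemmas \ref{lem:sections} and \ref{lem:labels}(2) we may assume that all its members have reduced labellings. These are compatible by Lemma \ref{lem:labels}(1).

For a labelled graph $E$, decorate each visit of a bi-infinite path to a vertex $v$ by the triple $(\mu,v,\nu)$. Here $\mu$ consists of the $a$ edges of the label before the visit, and $\nu$ of the $b$ edges after it. Let $D_{a,b}(E)$ have the triples that occur as vertices. Its edges are the consecutive pairs that occur, together with the path of $E$ between them. Thus $D_{0,0}(E)=E$.

We claim that $D_{a,b}$ and $D_{a,b+1}$ are homotopic on our family. Consider the poset of subsets $\Sigma\subseteq V\times\{b,b+1\}$ with two properties: every closed path meets the projection of $\Sigma$ to $V$, and there is no path of positive length with empty label from $v$ to $v'$ such that $(v,b+1),(v',b)\in\Sigma$. This poset is functorial for $E'\subseteq E$.

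Each $\Sigma$ defines a graph as above, using the triples with $(v,|\nu|)\in\Sigma$. If two triples occur at the same visit, the shorter one comes first. The second property says that the windows $\mu\nu$ move monotonically along a path. Hence the bi-infinite paths of this graph are again those of $E$, and inclusions of subsets give eliminations.

The poset is contractible. To see this, order $V$ so that paths with empty label are decreasing. For each $v$ in increasing order, if $(v,b)\in\Sigma$, add $(v,b+1)$ and then remove $(v,b)$. This moves every $\Sigma$ into $V\times\{b+1\}$. The two sections $V\times\{b\}$ and $V\times\{b+1\}$ now prove the claim. Symmetrically we can increase $a$.

So the family is homotopic to $D_{k,k}$ for every $k$. For large $k$, Lemma \ref{lem:labels}(3) shows that a word $\mu\nu$ of length $2k$ determines the visits at its midpoint and the edges leaving them. Take the graph of words of length $2k$ in $E_0$. Replace each vertex $\mu\nu$ by a path, consisting of this vertex followed by the triples $(\mu,v,\nu)$ in the order in which they are visited. The resulting graph contains both $D_{k,k}(E)$ and the graph of words, naturally in $E$. The graph of words does not depend on $E$. All graphs used inherit compatible labellings, so this is a null-homotopy in $\widetilde\G$.
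\end{proof}

\begin{rem}
An elimination changes the cross section of the suspension flow of the edge shift. So $\M(E)=\pi_1(|\G|,E)$ maps to the mapping class group of \cite{BC}, the group of flow equivalences modulo isotopy. This map is surjective, because flow equivalences are generated up to isotopy by the moves of Example \ref{ex:trace} and by subdivisions \cite{Williams,PS,BCE}. It is also injective. Represent $\Phi$ by a labelling of a graph of words. If the induced flow equivalence is isotopic to the identity, then it moves each bi-infinite path by a locally constant shift. The charts are then local prefix replacements, so $\Phi$ is trivial.
\end{rem}

\section{The determinant and Volodin's space}

In this section we construct the determinant. We then compute it on graphs that are built one row at a time, where it becomes the comparison map between Volodin's space and $\Omega K$.

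\subsection{The determinant of a marked graph}\label{sec:det}

Let $\Gr_J$ be the category of graphs without sinks that have distinct \emph{marked} vertices indexed by a finite set $J$. Marked vertices may not be eliminated. Equivalently, an object is a graph with sinks $J$ together with a row $A_j$ for each $j\in J$. There are two functors $\Gr_J\to\Gr_{J\setminus j}$. \emph{Closing} $j$ forgets the mark. \emph{Cutting} $j$ removes the edges leaving $j$ and then forgets the mark. Up to an elimination, cutting deletes the vertex.

The linear counterpart is the space $\cN_J$ of triples $\eta=(N,e,A)$, where $N$ is a finite spectrum and $e,A\colon\Sph^J\to N$. Closing $j$ replaces $N$ by $N/(e_j-A_j)$, and cutting replaces it by $N/e_j$. We write
\[
X^+(\eta)=N/(e-A),\qquad X^-(\eta)=N/e .
\]
Taking for $N$ the spectrum of the underlying graph with sinks gives maps $|\Gr_J|\to\cN_J$ that commute with closing and cutting.

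\begin{prop}\label{prop:det}
There are maps $\chi_J\colon\cN_J\to K$ and null-homotopies of the composites $|\Gr_J|\to\cN_J\to K$, all natural with respect to closing and cutting, such that $\chi_\emptyset$ is the canonical map $X\mapsto[X]$.
\end{prop}

\begin{proof}
For a finite quiver $Q$ without oriented cycles, let $\mathcal D(Q)$ be the stable category of presheaves of finite spectra on its path category. We identify vertices with the presheaves they represent. A functor between path categories, possibly sending some arrows to zero, induces an exact functor. By additivity, $K(Q):=K(\mathcal D(Q))$ is a product of copies of $K$ indexed by the vertices.

Let $Q_J$ have vertices $g$ and $r_j$, and arrows $s_j,t_j\colon r_j\to g$, for $j\in J$. Let $Q_J^0$ be the subquiver with all vertices and only the arrows $s_j$. To $\eta\in\cN_J$ we assign the object
\begin{equation}\label{eq:kronecker}
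\cofib\Big(\bigoplus_{j}r_j\xrightarrow{\ s_je_j-t_jA_j\ }N\otimes g\Big)\in\mathcal D(Q_J).
\end{equation}
Closing and cutting are induced by the functors that contract $s_j$ and send $t_j$ to the identity and to zero respectively. These functors agree on $Q_J^0$. So the composite
\[
\chi_J\colon\cN_J\to K(Q_J)\xleftarrow{\ \simeq\ }K(Q_J^0)\to K(*)=K
\]
is natural.

Now let $E\in\Gr_J$, and let $W$ be a removable set of unmarked vertices. Form the quiver with vertices $r_v$ and $g_v$, an arrow $s_v\colon r_v\to g_v$ for every vertex $v$, and an arrow $r_v\to g_w$ for every edge from $v$ to $w$. Contract the arrows $s_w$ with $w\in W$, and call the result $Q(E,W)$. It has no oriented cycles, because $W$ is removable.

The pairs $(E,W)$ are the objects of the twisted arrow category of $\Gr_J$, whose classifying space is $|\Gr_J|$. A morphism $(E',W')\to(E,W)$ is an inclusion $E'\subseteq E$ with $W'\cup(V\setminus V')\subseteq W$. It induces a functor $Q(E',W')\to Q(E,W)$, which sends an edge to the corresponding path.

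Let $\cX(E,W)\in\mathcal D(Q(E,W))$ be the coequalizer of the two maps $\bigoplus r_v\to\bigoplus g_v$ given by the $s_v$ and by the sum of all edges. These objects are coherently compatible with the above functors. Indeed, all structure maps of $\Row(E[r])$ are sums over sets of paths. They therefore lift to presheaves, with $g_v$ in level zero and $r_v$ in the higher levels. On colimits, an elimination again cancels generators against relations.

Let $Q^0(E,W)$ be the subquiver with all vertices and only the arrows $s_v$. Let $\pi\colon Q(E,W)\to Q_J$ keep $r_j$ and $s_j$ for $j\in J$, send the edges leaving $j$ to $t_j$, and collapse everything else to $g$. It sends $\cX(E,W)$ to the object \eqref{eq:kronecker}, and it maps $Q^0(E,W)$ to $Q_J^0$. Thus $\chi_J(E)$ is naturally the image of $[\cX(E,W)]$ under
\[
K(Q(E,W))\xleftarrow{\ \simeq\ }K(Q^0(E,W))\to K .
\]
The first map has a natural inverse, induced by sending all edges of $E$ to zero. The resulting exact functor to spectra takes $\cX(E,W)$ to the cofibre of the identity of $\Sph^V$, which is zero. This is the required null-homotopy.
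\end{proof}

\begin{defn}
For a square spectrum $X$, let $\G_X$ be the fibre of $|\G|\to\cN_\emptyset$ over $X$. The \emph{determinant} $\det\colon\G_X\to\Lambda_X$ is the map given by the null-homotopy of Proposition \ref{prop:det} for $J=\emptyset$.
\end{defn}

\subsection{Towers}

\begin{defn}
Let $M$ be a monoid with objects $g_j$ indexed by a finite set $I$, and let $\alpha$ be a partial order on $I$. An \emph{$\alpha$-tower} on $M$ is an inductive choice of objects $A_j\in M_{\{i<j\}}$, where for an initial segment $T\subseteq I$ we put
\[
M_T=M/(g_i\sim A_i,\ i\in T).
\]
We call the $A_j$ the \emph{rows} and $M_I$ the \emph{total monoid} of the tower. Towers form a space $\Tow_\alpha(M)$, which is covariant for enlarging $\alpha$. We put $\Tow(M)=\colim_\alpha\Tow_\alpha(M)$.
\end{defn}

Let $\Pi_\alpha$ be the poset of pairs $T\subseteq U$ of initial segments for which $U\setminus T$ is an antichain. There is a morphism $(T,U)\to(T',U')$ when $T\subseteq T'\subseteq U'\subseteq U$. Let $\Gr(T,U)$ be the category of graphs with sinks $I\setminus T$ and with a row for each element of $U\setminus T$. A morphism of $\Pi_\alpha$ turns the sinks in $T'\setminus T$ into ordinary vertices with the given rows, and forgets the rows in $U\setminus U'$.

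\begin{lemma}\label{lem:limit}
The poset $\Pi_\alpha$ is contractible. The fibre over $E$ of the evaluation $\lim_{\Pi_\alpha}|\Gr(T,U)|\to|\Gr(I)|$ at $(\emptyset,\emptyset)$ is $\Tow_\alpha(\B(E))$, naturally in $\alpha$.
\end{lemma}

\begin{proof}
A point of the limit determines a tower, whose row $A_j$ is read off at the pair $(\{i<j\},\{i\leq j\})$. For an initial segment $I'$, let $\Pi(I')$ consist of the pairs contained in $I'$. Let $m$ be maximal in $I'$, and let $\Pi'\subseteq\Pi(I'\setminus m)$ consist of the pairs with $T\supseteq\{i<m\}$. Then $\Pi(I')$ is obtained from $\Pi(I'\setminus m)$ by attaching the cylinder
\[
(T,U)\leftarrow(T,U\cup m)\to(T\cup m,U\cup m),\qquad(T,U)\in\Pi' .
\]
This proves contractibility by induction.

By Corollary \ref{cor:fibres}, restricting the limit from $\Pi(I')$ to $\Pi(I'\setminus m)$ has fibre $\lim_{\Pi'}\B(E)_T$. For each initial segment $T_0\supseteq\{i<m\}$, the pairs in $\Pi'$ with $T\subseteq T_0$ form a contractible poset, since intersecting $U$ with $T_0$ retracts it onto a poset of the kind just considered. By cofinality the limit is $\B(E)_{\{i<m\}}$. This is the space of choices of the row $A_m$.
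\end{proof}

Evaluating at $(I,I)$ gives a map $\rho\colon\Tow(\B(E))\to|\Gr(\emptyset)|$ which lifts the total monoid.

\subsection{Comparison with Volodin's space}

Connective spectra are the grouplike monoids, so we can consider towers on $\Sph^I$ with its standard basis. Dividing all stages by $\Sph^I$ gives a tower on the zero spectrum. Its total spectrum is $\Sigma F$, for a free module $F$ of rank $|I|$. A tower on $\Sph^I$ is the same as a tower on $0$ together with a map $F\to\Sph^I$.

The space $\Tow_\alpha(0)$ classifies $\alpha$-filtered modules whose graded pieces are identified with $\Sph$. It is therefore the classifying space of the group of $\alpha$-unitriangular matrices over $\Sph$. Put
\[
\mathbf Y_I=\colim_\alpha\Tow_\alpha(0),
\]
with the map $F\colon\mathbf Y_I\to BGL_I(\Sph)$. We stabilize by adding to $I$ an element which is incomparable to all others. The following theorem is due to Suslin \cite{Suslin} for rings, and to Fiedorowicz, Ogle and Vogt \cite{FOV} for $A_\infty$ ring spaces such as $\Omega^\infty\Sph$.

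\begin{theorem}\label{thm:volodin}
The space $\mathbf Y_\infty=\colim_I\mathbf Y_I$ is acyclic, and it is the fibre of the plus construction $BGL(\Sph)\to BGL(\Sph)^+$.
\end{theorem}

Let $X$ be square, and let $\bar g\colon\Sph^I\to X$ be surjective on $\pi_0$. Its fibre is free of rank $|I|$. Let $\Vol(\bar g)$ be the space of towers on $\Sph^I$ whose total spectrum is identified with $X$ under $\Sph^I$. By the above, it is the fibre of $\mathbf Y_I\to BGL_I(\Sph)$ over the fibre of $\bar g$. When stabilizing, we extend $\bar g$ by zero.

A tower on $\Sph^I$ with stages $N_T$ gives compatible points $(N_T/\Sph^{I\setminus U},e,A)$ of the spaces $\cN_{U\setminus T}$. Applying $\chi$ gives a map $|\Pi_\alpha|\to K$ with value $0$ at $(\emptyset,\emptyset)$ and value $[N_I]$ at $(I,I)$. Since $\Pi_\alpha$ is contractible, this defines a map
\[
\nu\colon\Vol(\bar g)\to\Lambda_X .
\]

\begin{prop}\label{prop:volodin}
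\leavevmode
\begin{enumerate}
\item The maps $\nu$ are compatible with stabilization and induce an equivalence in the colimit over $I$.
\item Let $E$ be a graph with sinks $I$ such that $\Sph^I\to X(E)$ is an equivalence. On towers on $\B(E)$, the null-homotopy of Proposition \ref{prop:det} pulled back along $\rho$ is given by applying $\nu$ to the group completed tower, up to translation by a fixed loop. This loop is the determinant of $E$ with its sinks deleted.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), the object \eqref{eq:kronecker} attached to a pair $(T,U)$ receives a natural map from $\Sph^I\otimes g$. Its cofibre depends only on the associated tower on $0$. By additivity, $\nu$ is thus induced by a homotopy from the map $[F]\colon\mathbf Y_I\to K$ to the constant map at $[\Sph^I]$. Stabilization adds to the cofibre a summand $\Sigma r_j$ or $\Sigma g$, on which $\chi$ is constant. So these homotopies are compatible. A null-homotopy of a map from the acyclic space $\mathbf Y_\infty$ to $K$ is unique up to a constant loop. Hence the claim follows from Theorem \ref{thm:volodin}.

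For (2), regard the sinks in $I\setminus U$ as ordinary vertices with empty rows. This gives functors $\Gr(T,U)\to\Gr_{U\setminus T}$, under which the morphisms of $\Pi_\alpha$ act by closing and cutting. By Lemma \ref{lem:limit} and the naturality in Proposition \ref{prop:det}, a tower on $\B(E)$ gives a null-homotopy of the whole map $|\Pi_\alpha|\to K$. Its values at $(\emptyset,\emptyset)$ and at $(I,I)$ differ by the path $\nu$.
\end{proof}

\section{The homology of mapping class groups}

In this section we prove Theorem B. We first show that large objects of $\B(E)$ are homologically the same as points of its group completion. We then study the effect of adjoining a vertex to a graph, and conclude by an induction on the homological degree.

\subsection{Absorbing objects}

The following form of a standard homological stability argument will be used twice.

\begin{lemma}\label{lem:resolution}
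Let $Y\to\Lambda$ be a map, $Y_\bullet\to Y$ an augmented semi-simplicial space, and $Y_\bullet\to L_\bullet$ a semi-simplicial map. Write $Y_\eta$ for the fibre over a point $\eta$ of some $L_p$. Suppose that
\begin{enumerate}[label=(\roman*)]
\item every map from a finite complex to $Y$ lifts to $\|Y_\bullet\|$ up to homotopy;
\item $\|L_\bullet\|$ is contractible;
\item $H_i(\Lambda,Y_\eta)=0$ for all $i<n$ and all $\eta$.
\end{enumerate}
Then $H_n(\Lambda,Y)$ is generated by the images of the groups $H_n(\Lambda,Y_\eta)$ with $\eta\in L_0$.
\end{lemma}

\begin{proof}
By (iii) and the Serre spectral sequence, $H_i(L_p\times\Lambda,Y_p)$ vanishes for $i<n$, and for $i=n$ it is generated by the fibres. By (ii) and the skeleton filtration, $H_n(L_0\times\Lambda,Y_0)$ maps onto $H_n(\Lambda,\|Y_\bullet\|)$. By (i), the latter maps onto $H_n(\Lambda,Y)$.
\end{proof}

An object of a monoid $M$ is \emph{absorbing} if every object is a summand of it. These objects form a union of components $M^{\abs}$.

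\begin{prop}\label{prop:absorbing}
Let $E$ be as in Lemma \ref{lem:concrete}. Suppose that all vertices and sinks can be reached from a strongly connected irreducible subgraph. Then $\B(E)^{\abs}\to\Omega^\infty X(E)$ is acyclic.
\end{prop}

\begin{proof}
For a vertex $v$ of the subgraph, $g_v$ contains two copies of itself and a copy of every generator. So it is absorbing. It follows that all fibres $F_\gamma$, for $\gamma\in\Omega^\infty X(E)$, are non-empty.

By the group completion theorem \cite{MS,RW}, the telescope of adding $g_v$ maps acyclically to $\Omega^\infty X(E)$. Thus every reduced homology class of $F_\gamma$ is killed by adding some multiple of $g_v$. Every absorbing object contains this multiple, so the class is killed by adding any absorbing object.

Consider the semi-simplicial space with $p$-simplices $(\B(E)^{\abs})^{p+2}$, whose $i$-th face adds the $i$-th object to the last one. It is augmented over $\B(E)^{\abs}$ by the sum. Its fibre over $U$ is the set of $(p+1)$-tuples of disjoint absorbing clopen subsets with absorbing complement.

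Every absorbing $U$ has infinitely many points all of whose clopen neighbourhoods are absorbing. Given a map from a finite simplicial complex to $\B(E)^{\abs}$, choose such a point at each vertex, so that the points at adjacent vertices are distinct. Small neighbourhoods of these points define a lift to the realization.

Now pass to the fibre over $\gamma$, and apply Lemma \ref{lem:resolution} with $\Lambda=*$ and $L_p=(\Omega^\infty X(E))^{p+1}$. Suppose that all the spaces $F_\gamma$ have trivial reduced homology below degree $n$. Then $\widetilde H_n(F_\gamma)$ is generated by the images of groups $\widetilde H_n(F_{\gamma'}\times F_{\gamma''})$ under addition. By the K\"unneth theorem, these groups are generated by products of a reduced class with a point. We have seen that such classes map to zero.
\end{proof}

\begin{example}\label{ex:Z}
Let $\cZ$ be the monoid generated by an object $o$ with $o\sim2o$. Then $\cZ=*\sqcup B\V$, and its group completion is zero. The proposition recovers the acyclicity of $\V$ from \cite{SW}.
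\end{example}

Let $\cQ_I$ be the monoid of the graph with one ordinary vertex $c$, which has two loops and one edge to each sink $j\in I$. The map $\Fin^I\to\cQ_I$ becomes an equivalence after group completion. Let $\Tow^{\abs}_\alpha(\cQ_I)$ consist of the towers all of whose rows are absorbing, or equivalently contain the generator $g_c$. This condition is preserved by enlarging $\alpha$, and $\rho$ maps such towers to $|\G|$.

For $\bar g\colon\Sph^I\to X$ as before, let $\cH(\bar g)$ be the fibre of $\colim_\alpha\Tow^{\abs}_\alpha(\cQ_I)$ over $\bar g$. We have maps
\begin{equation}\label{eq:span}
\Vol(\bar g)\longleftarrow\cH(\bar g)\xrightarrow{\ \rho\ }\G_X .
\end{equation}

\begin{cor}\label{cor:onto}
The left map in \eqref{eq:span} is acyclic, and $\det\colon\G_X\to\Lambda_X$ is surjective in homology.
\end{cor}

\begin{proof}
Both $\Tow^{\abs}_\alpha(\cQ_I)$ and $\Tow_\alpha(\Sph^I)$ are iterated fibrations, with one step for each row. On each fibre the map between them is acyclic by Proposition \ref{prop:absorbing}. Taking the colimit over $\alpha$ and then the fibre over $\bar g$ proves the first claim. The second follows from Proposition \ref{prop:volodin}.
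\end{proof}

\subsection{Handles}

Call a marked graph \emph{good} if its unmarked vertices span an irreducible graph, and each marked vertex is joined to the main component of that graph, in both directions, by paths with unmarked interior. Good graphs form a union of components $\G_J$ of $\Gr_J$, and closing a mark preserves goodness. For $\eta\in\cN_J$, let $\G_\eta$ be the fibre of $|\G_J|\to\cN_J$. Cutting and closing all marks gives maps
\[
\G_{X^-(\eta)}\longleftarrow\G_\eta\longrightarrow\G_{X^+(\eta)} .
\]

\begin{lemma}\label{lem:handle}
The left map is acyclic. The two determinants on $\G_\eta$ correspond under an equivalence $\Lambda_{X^-(\eta)}\simeq\Lambda_{X^+(\eta)}$.
\end{lemma}

\begin{proof}
Factor cutting by first forgetting the rows of the marked vertices and then deleting the sinks. On $\cN_J$, this first forgets $A$ and then passes from $(N,e)$ to $N/e$. By Corollary \ref{cor:fibres}, the maps on fibres for the two steps are
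\[
(\B(E')^{\abs})^J\to(\Omega^\infty N)^J\qquad\text{and}\qquad(\B(E^t)^{\abs})^J\to\Map(X(E),\Sigma\Sph)^J .
\]
Here $E'$ is the graph with sinks and $E$ is its unmarked part, which we may take to be strongly connected. Goodness is exactly the condition that the rows and columns are absorbing.

The second map sends a column to the class of the extension it defines. This is the group completion map for $\Map(X(E),\Sigma\Sph)=\Omega^\infty\cofib(1-A^t)$. So both maps are acyclic by Proposition \ref{prop:absorbing}.

By Proposition \ref{prop:det}, the two determinants differ by the path from $[X^-(\eta)]$ to $[X^+(\eta)]$ through $\chi_J(\eta)$. This path depends only on $\eta$.
\end{proof}

A \emph{handle} is a point $\eta\in\cN_J$ with $|J|=1$ and $X^-(\eta)$ square. By the lemma it defines an operator
\[
\eta_*\colon H_*(\G_{X^-(\eta)})\cong H_*(\G_\eta)\longrightarrow H_*(\G_{X^+(\eta)}),
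\]
which preserves the kernel of $\det_*$.

\begin{lemma}\label{lem:factor}
If a class in $H_*(\G_X)$ is killed by some composite of handle operators, then it is killed by every handle operator.
\end{lemma}

\begin{proof}
By induction it suffices to show the following. For handles $\eta,\theta$ with $X^-(\eta)=X^-(\theta)=X$, there are handles $\theta',\theta''$ with $\eta_*=\theta''_*\theta'_*\theta_*$.

Let $x_\eta,x_\theta\colon X\to\Sigma\Sph$ be the two extension classes. Let $N$ be the extension of $X$ by $\Sph e_1\oplus\Sph e_2$ with classes $x_\theta$ and $x_\eta-x_\theta$. Then $N/e_2$ and $N/(e_1-e_2)$ are the spectra underlying $\theta$ and $\eta$. Choose $A_1,A_2\in\pi_0N$ such that $A_1$ lifts the row of $\theta$ and $A_1+A_2$ lifts the row of $\eta$. This gives a point $\zeta\in\cN_{\{1,2\}}$.

Given a graph in $\G_\zeta$, split the marked vertex $2$ into a vertex $u$ carrying its incoming edges and a vertex $w$ carrying its outgoing edges. Add one edge from $u$ to $1$ and one from $1$ to $w$. Eliminating $u$ and $w$ merges the two marked vertices into one, which is attached according to $\eta$. On the other hand, we can adjoin the vertices $1$, $u$, $w$ one after the other. Each step is a good marked graph whose linear data depend only on $\zeta$, and the first step is $\theta$. Since $\G_\zeta\to\G_X$ is a homology isomorphism, the claim follows.
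\end{proof}

\subsection{Handles kill the kernel of the determinant}

We now construct a composite of two handle operators that takes values in the image of the spaces $\cH(\bar g)$.

Let $\cQ$ be generated by objects $c$ and $w$ with $c\sim2c+w$. Adding $w$ to the relation shows that $c+w$ is isomorphic to its double. So we get a map
\[
\cZ\oplus\Fin\to\cQ,\qquad o\mapsto c+w,\quad 1\mapsto w,
\]
which is an equivalence after group completion. For a monoid $M$ under $\cZ$ and an object $y$ of $M$, let $\Theta(M,y)$ be the pushout of $M\leftarrow\cZ\oplus\Fin\to\cQ$. It has the same group completion as $M$. For example,
\begin{equation}\label{eq:core}
\Theta\Big(\cZ\oplus\Fin^I,\sum_jg_j\Big)=\cQ_I .
\end{equation}

For $E\in\G$ consider columns with entries in $\cZ$, that is objects $x$ of $\cZ^V=\Row(E^t)\otimes\cZ$. Put
\[
\B(E,x)=(\cZ\oplus\Fin^V)/(g_v\sim A_v+x_v).
\]
This monoid is invariant under eliminations, and its group completion is $X(E)$. By Lemma \ref{lem:chain}, the space $\colim_{\G}\cZ^V$ has fibre $\B(E^t)\otimes\cZ$ over $E$. Let $\cE$ be the complement of its zero section.

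For $\bar y\in\Omega^\infty X$, let $\cE(X,\bar y)$ be the space of the following data: a point $(E,x)$ of $\cE$, an equivalence $X(E)\simeq X$, an absorbing object $y$ of $\B(E,x)$, and a path from the class of $y$ to $\bar y$.

If $x$ and $y$ are written as sums of generators, then $\Theta(\B(E,x),y)$ has the presentation
\begin{equation}\label{eq:theta}
g_v\sim A_v+x_v,\qquad o\sim y+c,\qquad c\sim c+o .
\end{equation}
This is the monoid of an irreducible graph. By Theorem \ref{thm:aspherical} we thus obtain a map $\Theta\colon\cE(X,\bar y)\to\G_X$.

\begin{lemma}\label{lem:theta}
The projection $\cE(X,\bar y)\to\G_X$ is acyclic. The resulting endomorphism $\Theta_*$ of $H_*(\G_X)$ is a composite of two handle operators.
\end{lemma}

\begin{proof}
Let $E$ be strongly connected. By Example \ref{ex:Z}, the map from $\cZ$ to the Boolean monoid $\{0,1\}$ is acyclic. Hence $\B(E^t)\otimes\cZ$ maps acyclically to the realization of a simplicial monoid $[r]\mapsto\{0,1\}^{V\times[r]}$.

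In this monoid $a+a=a$ holds identically. So doubling is the identity on the homotopy groups of each component, and the components are contractible. In its monoid of components, each generator dominates its predecessors. Since $E$ is strongly connected, all generators are equal there, and there is only one non-zero component. Thus $\cE\to|\G|$ is acyclic. The space of choices of $y$, with its path, is acyclic by Proposition \ref{prop:absorbing}.

Let $\eta$ be the handle with $N=X\oplus\Sph$, with $e$ the inclusion of $\Sph$, and with $A=(\bar y,0)$. Call the marked vertex of a graph in $\G_\eta$ by the name $o$. Its column $x$ and its row $y$ define a map $\G_\eta\to\cE(X,\bar y)$ over $\G_X$. This is a homology isomorphism by Lemma \ref{lem:handle}. By \eqref{eq:theta}, the map $\Theta$ is given on $\G_\eta$ by closing $o$ and then adjoining a vertex $c$ with edges $o\to c$, $c\to c$ and $c\to o$. With $c$ marked, this graph is good and its linear data depend only on $\eta$.
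\end{proof}

The next lemma turns a family of graphs with varying vertex sets into a family of towers on a fixed set.

\begin{lemma}\label{lem:globalize}
For every class $u\in H_n(\G_X)$ there are a map $\bar g\colon\Sph^I\to X$ which is surjective on $\pi_0$, a space $Y$, and maps
\[
Y\to\cE\Big(X,\sum_j\bar g_j\Big),\qquad\tau\colon Y\to\Tow(\cZ\oplus\Fin^I)
\]
with the following properties.
\begin{enumerate}
\item The class $u$ lifts to $H_n(Y)$.
\item Every row of $\tau$ contains $o$.
\item The total monoid of $\tau$ is identified with $\B(E,x)$ under $\cZ$, and the class of each $g_j$ is identified with $\bar g_j$. The object $y$ and its path are obtained by summing over $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent $u$ on a family $p\mapsto E_p$ with a lift $|P|\to\G_X$.

We first arrange that all vertex sets $V_p$ are subsets of one finite set $I$, and that for each $j\in I$ the poset $P_j=\{p\mid j\in V_p\}$ is contractible. For a chain $\sigma=(p_0<\dots<p_k)$, take $E_{p_k}$ and replace each vertex $v$ by a path of copies $(v,p_i)$, one for each $i$ with $v\in V_{p_i}$. This is a family on the barycentric subdivision of $P$. It is homotopic to the original one, since both are contained in the family with one further copy of each vertex of $E_{p_k}$. The vertex $(v,p)$ is present exactly for the chains containing $p$, and these have a least element. We rename this family $p\mapsto E_p$.

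The generator $g_j$ now defines a map $|P_j|\to\Omega^\infty X$. Choose a homotopy from it to a constant $\bar g_j$. Let $Y(p)$ be the space of the following data:
\begin{itemize}
\item a column $x\in\cZ^{V_p}$ all of whose entries are non-zero;
\item for each $j\notin V_p$, an absorbing object $g_j$ of $\B(E_p,x)$ with a path from its class to $\bar g_j$.
\end{itemize}
It is acyclic by Proposition \ref{prop:absorbing}. For $p\leq q$, elimination gives a map $Y(q)\to Y(p)$, where for $j\in V_q\setminus V_p$ we record the generator $g_j$. So $Y=\colim Y(p)$ maps acyclically to $|P|$. Taking $y=\sum_jg_j$ gives the first map and property (1).

It remains to construct $\tau$. For $p\leq q$ and a point of $Y(q)$, we define a tower $\tau(p,q)$. Its order places $V_q$ below $I\setminus V_q$ and has no other relations. The row of $j\in V_q$ is obtained from $A_j+x_j$ by repeatedly substituting the rows of the vertices of $V_q\setminus V_p$, until only $\cZ$ and the generators in $V_p$ occur. These rows present $\B(E_q,x)$. The row of $j\notin V_q$ is the chosen object $g_j$ of that monoid. Thus $\tau(p,q)$ satisfies (2) and (3).

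We glue these towers over the edgewise subdivision of $|P|$. A simplex of it is a chain
\[
\sigma=(p_0\leq\dots\leq p_m\leq q_m\leq\dots\leq q_0),
\]
with vertices $(p_i,q_i)$. Let $\alpha_\sigma$ be the order generated by the following relations:
\begin{itemize}
\item $V_{q_i}$ lies below its complement, for every $i$;
\item $w<j$ whenever $w\in V_{p_m}\setminus V_{p_0}$ and there is a path of positive length in $E_{q_m}$ from $j$ to $w$ that avoids $V_{p_0}$ after its start.
\end{itemize}
This is a partial order because $V_{q_m}\setminus V_{p_0}$ is removable. It contains $\alpha_{\sigma'}$ for each face $\sigma'$ of $\sigma$.

Over $Y(q_0)$, all the towers $\tau(p_i,q_i)$ have the same image in $\Tow_{\alpha_\sigma}$. For $j\in V_{q_m}$, the row of $\tau(p_i,q_i)$ turns into that of $\tau(p_0,q_0)$ on substituting rows of vertices of $V_{p_i}\setminus V_{p_0}$, and those that occur lie below $j$. For $j\notin V_{q_m}$, all of $V_{q_m}$ lies below $j$, and each of the rows represents the object $g_j$ of $\B(E_{q_m},x)$.

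The spaces $\Tow_\alpha(\cZ\oplus\Fin^I)$ that occur here are groupoids, by Lemma \ref{lem:concrete}. So coherence of these identifications amounts to a cocycle condition. It holds because each identification is the tautological one between two decompositions of the same space of paths.

We thus have maps $Y(q_0)\to\Tow_{\alpha_{\sigma'}}$, natural in pairs $\sigma'\subseteq\sigma$. Taking the colimit over these pairs defines $\tau$.
\end{proof}

\begin{prop}\label{prop:kill}
Every handle operator on $H_*(\G_X)$ kills the kernel of $\det_*$.
\end{prop}

\begin{proof}
Let $\det_*u=0$, and take $\bar g$, $Y$, $\tau$ and a lift $\tilde u\in H_n(Y)$ as in Lemma \ref{lem:globalize}. Push the towers $\tau$ forward along $\cZ\oplus\Fin^I\to\cQ_I$. The object $o$ becomes absorbing, so we get a map $Y\to\cH(\bar g)$. By \eqref{eq:core}, the new total monoid is $\Theta(\B(E,x),y)$. By Theorem \ref{thm:aspherical}, the composite with $\rho$ therefore sends $\tilde u$ to $\Theta_*u$.

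Lemmas \ref{lem:handle} and \ref{lem:theta} give $\det_*\Theta_*u=0$. By Proposition \ref{prop:volodin}, the image of $\tilde u$ in $H_n(\Vol(\bar g))$ vanishes after enough stabilizations. Stabilization can be carried out on $\tau$ itself, by adding new incomparable indices with row $o$. This preserves the properties in Lemma \ref{lem:globalize} and does not change $\sum_j\bar g_j$. So we may assume that $\tilde u$ vanishes in $H_n(\Vol(\bar g))$.

By Corollary \ref{cor:onto}, it then vanishes in $H_n(\cH(\bar g))$. Thus $\Theta_*u=0$, and Lemmas \ref{lem:factor} and \ref{lem:theta} finish the proof.
\end{proof}

\subsection{Proof of the main theorems}

The categories $\G_{[p]}$ of good graphs with $p+1$ ordered marks form a semi-simplicial category. Its face maps close a mark, and it is augmented over $\G$.

\begin{lemma}\label{lem:lift}
Every map from a finite complex to $|\G|$ lifts, up to homotopy, to the realization of $[p]\mapsto|\G_{[p]}|$.
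\end{lemma}

\begin{proof}
Take a family $p\mapsto E_p$. Choose a primitive closed path $\gamma_p$ in each $E_p$, such that for every $q$ the paths $\gamma_p$ with $p\leq q$ define distinct periodic orbits of $E_q$. This is possible because each graph has infinitely many periodic orbits. Put
\[
\cT_q=\{\gamma_p^k\mid p\leq q\}.
\]
We claim that for large $k$ the following hold.
\begin{enumerate}[label=(\alph*)]
\item The set $\cT_q$ is unnested.
\item The bi-infinite paths avoiding $\cT_q$ form an infinite irreducible subshift.
\item For each word of $\cT_q$ there is a bi-infinite path which contains it exactly once and contains no other word of $\cT_q$.
\end{enumerate}

Fix one further periodic orbit $\delta$ of $E_q$. Choose $\ell$ at least the diameter of $E_q$, and so large that a word of length $\ell$ occurs in at most one of the chosen orbits, and there in at most one phase. Let $k>4\ell$. Then (a) is clear.

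Suppose that a path avoids $\cT_q$, and that its last $2\ell$ edges do not lie in the orbit of any $\gamma_p$. Continue it by at most $\ell$ edges to $\delta$, and follow $\delta$ forever. This creates no occurrence of a word of $\cT_q$, since such an occurrence would have length at most $4\ell$. A path avoiding $\cT_q$ must break off every run along a $\gamma_p$, so it can be continued in this way from arbitrarily late positions. The same holds on the left. Any two words of the subshift can therefore be joined through a long run along $\delta$. For large $k$ the subshift contains a second periodic orbit, so it is infinite. This proves (b). For (c), extend $\gamma_p^k$ on both sides, leaving its orbit before a further period is complete, and continue to $\delta$ in the same way.

Now consider the twisted arrow poset of pairs $p\leq q$, in which $p$ decreases and $q$ increases. By Lemma \ref{lem:sections}, $(p,q)\mapsto\Sec_{\cT_p}(E_q)$ is a functor to contractible posets. To $\cW\in\Sec_{\cT_p}(E_q)$ assign the graph $D(\cW)$ with the marks $\cT_p$, ordered by a fixed total order on $P$. It is good by (b) and (c). This defines a map to the realization of $[p]\mapsto|\G_{[p]}|$. After forgetting the marks, it extends over the functor $\Sec_\emptyset(E_q)$. That functor has the section given by the words of length zero, which is the original family.
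\end{proof}

\begin{proof}[Proof of Theorem B]
We prove by induction on $n$ that $H_n(\Lambda_X,\G_X)=0$ for all square spectra $X$.

Let $Y_p$ and $L_p$ be the fibres over $X$ of the maps from $|\G_{[p]}|$ and from $\cN_{[p]}$ to $\cN_\emptyset$ that close all marks. The fibres of $Y_p\to L_p$ are the spaces $\G_\eta$. We check the hypotheses of Lemma \ref{lem:resolution} for $\G_X\to\Lambda_X$. Hypothesis (i) follows from Lemma \ref{lem:lift}.

A point of $L_p$ is an extension $N$ of $X$ by $\Sph^{[p]}$, together with a map $e\colon\Sph^{[p]}\to N$. Equivalently, it consists of maps $a_i\colon X\to\Sigma\Sph$ and $b_j\colon\Sph\to X$, with null-homotopies of all composites $a_ib_j$. So the map from $L_p$ to its matching object is an equivalence for $p\geq2$. For $p\leq1$ it is surjective on components, because $\pi_0\Sigma\Sph=0$. Thus $L_\bullet$ is a hypercover of the point, and its realization is contractible \cite[\S A.5]{Lurie}. This is (ii).

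For $\eta\in L_p$ the spectrum $X^-(\eta)$ is square. Hence (iii) follows from Lemma \ref{lem:handle} and the inductive hypothesis.

It follows that $H_n(\Lambda_X,\G_X)$ is generated by the images of the groups $H_n(\Lambda_X,\G_\eta)$, for handles $\eta$. By Corollary \ref{cor:onto}, these relative groups are the kernels of $\det_*$ on $H_{n-1}(\G_X)$ and on $H_{n-1}(\G_{X^-(\eta)})$. The map between them is $\eta_*$, which is zero by Proposition \ref{prop:kill}. This completes the induction.

The determinant is the map on fibres of a map over $\cN_\emptyset$ from $|\G|$ to the fibre of $\cN_\emptyset\to K$. The last assertion of the theorem therefore follows from the Serre spectral sequence and Theorem \ref{thm:aspherical}.
\end{proof}

\begin{proof}[Proof of Theorem A]
The graph with one vertex and two loops has $X(E)=0$. By Theorem \ref{thm:aspherical} and Example \ref{ex:thompson}, the space $B\Out(\V)$ is a component of $\G_0$. By Theorem B it has the homology of a component of $\Lambda_0=\Omega K$, and all components of $\Omega K$ are equivalent. The kernel of $\Aut(\V)\to\Out(\V)$ is the acyclic group $\V$.
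\end{proof}

\begin{cor}\label{cor:rational}
Let $\Gamma$ be either $\M(E)$ for an irreducible graph with $\det(1-A)\neq0$, or $\Out(\V_{n,r})$ for some $n\geq2$ and $r\geq1$. Then
\[
H^*(\Gamma;\Q)\cong\Q[x_4,x_8,x_{12},\dots].
\]
\end{cor}

\begin{proof}
In both cases all homotopy groups of $\Aut(X(E))$ are finite, and $\Gamma$ is the preimage in $\M(E)$ of a subgroup of $\pi_0\Aut(X(E))$. By Theorem B, the space $B\Gamma$ has the homology of a principal $\Omega_0K$-fibration over a connected covering of $B\Aut(X(E))$. Such a covering is rationally acyclic. Finally, $\Omega_0K$ has one rational homotopy class in each of the degrees $4,8,12,\dots$ and no others, by \cite{Borel}.
\end{proof}

\phantomsection\end{document}
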